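\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\bX}{\mathbf X}
\newcommand{\cC}{\mathcal C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title[Discrete horocycles along monomials]{Joint equidistribution of discrete horocycles along monomials of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the joint distribution of the points $(b_jx^{e_j}+i)/q$, $1\le j\le k$, on a product of modular surfaces, as $x$ runs over the residues modulo a large prime $q$. We prove unconditionally that they equidistribute, under conditions on greatest common divisors and with no restriction on the size of the exponents. The main new ingredient is that the rational diagonal torus acts on automorphic forms with singular spectrum. As an application, we count the solutions of $(u/v)^e\equiv u'/v' \pmod q$ in variables of size $\sqrt q$, uniformly in $e$.
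\end{abstract}

\maketitle

\section{Introduction}

Many questions on small solutions of congruences reduce to the distribution of Hecke points. The basic example is the discrete horocycle
\[
P_q(x)=\SL_2(\Z)\begin{pmatrix} q^{-1/2}& xq^{-1/2}\\ 0&q^{1/2}\end{pmatrix}\in X:=\SL_2(\Z)\backslash \SL_2(\R),\qquad x\in\F_q,
\]
where $q$ is a prime. The point $P_q(x)$ lies over $(x+i)/q$ and represents the lattice $q^{-1/2}\{(v,u)\in\Z^2: u\equiv xv \bmod q\}$. As $q\to\infty$, these points equidistribute with respect to the Haar probability measure on $X$ (see \cite{COU}).

Joint distribution problems of this kind were raised, for Heegner points, by Ph. Michel and A. Venkatesh \cite{MV}. Their mixing conjecture was studied by I. Khayutin \cite{Kh} and by V. Blomer, F. Brumley and I. Khayutin \cite{BBK}. For $c\in\F_q^\times$, put
\[
h_q(c)=\min\{|uv| : u,v\in\Z,\ q\nmid uv,\ u\equiv cv \bmod q\}.
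\]
V. Blomer and Ph. Michel \cite{BM} proved the unipotent form of the conjecture: the pairs $(P_q(x),P_q(cx))$ equidistribute on the product of two modular curves if $h_q(c)\to\infty$. They also treated several linear shifts, and E. Assing \cite{As} treated composite moduli. Monomials of fixed degree were considered by M. Einsiedler, M. Luethi and N. Shah \cite{ELS}, on products of $X$ with a torus.

For a \emph{fixed} exponent $e$, the pairs $(P_q(x),P_q(bx^e))$ are within reach of the joinings theorem of M. Einsiedler and E. Lindenstrauss \cite{EL}, because replacing $x$ by $2x$ or $3x$ multiplies both coordinates by fixed rational numbers. This is no longer so when $e$ grows with $q$. Then $2^e$ may be any residue, and the limit measure inherits no evident invariance. On tori, the problem for arbitrary exponents was solved by J. Bourgain \cite{Bo} using sum-product estimates. We know of no corresponding result on $X\times X$. Here the pairs $(x,bx^e)$ form a coset whose size is the square root of that of $(\F_q^\times)^2$, and the Lindel\"of hypothesis, applied term by term to the expansion in Dirichlet characters, gives nothing beyond the trivial bound.

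In this paper, we treat arbitrary exponents and any number of factors. Our approach rests on the following orthogonality criterion.

\begin{theorem}\label{criterion}
For each $q$ in an infinite set of primes, let $K_q:\F_q^\times\to\mathbb C$ satisfy $|K_q|\le1$. Suppose that
\[
\sum_{r\in\Q_{>0}}\ \limsup_{q\to\infty}\Big|\frac1{q-1}\sum_{x\in\F_q^\times}K_q(rx)\overline{K_q(x)}\Big|^2<\infty .
\]
Then, for every bounded continuous function $\varphi$ on $X$ of mean zero,
\[
\sum_{x\in\F_q^\times}K_q(x)\varphi(P_q(x))=o(q).
\]
\end{theorem}

This resembles the criterion of I. K\'atai \cite{Kat} for multiplicative functions, but only complete sums occur. For trace functions of bounded conductor, \'E. Fouvry, E. Kowalski and Ph. Michel \cite{FKM} obtained such orthogonality with a power saving. Theorem \ref{criterion} needs no algebraic structure, so $K_q$ may itself be built from horocycles. This leads to our main result.

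\begin{theorem}\label{main}
Fix integers $k\ge1$, $s\ge0$, $A\ge2$ and a function $g(q)$ tending to infinity. For each $q$ in an infinite set of primes, let $e_1,\dots,e_k,d_1,\dots,d_s\in\Z$ and $b_1,\dots,b_k,a_1,\dots,a_s\in\F_q^\times$ be given, with
\[
(e_j,q-1)\le A,\qquad (d_l,q-1)\le A,\qquad (d_l-d_{l'},q-1)\le q^{1-1/A}\quad (l\ne l').
\]
Suppose that each pair $i\ne j$ satisfies one of the following conditions.
\begin{enumerate}
\item[(i)] Both $(e_i-e_j,q-1)$ and $(e_i+e_j,q-1)$ are at most $(\log q)^A$.
\item[(ii)] For some $\epsilon=\pm1$, we have $e_i\equiv\epsilon e_j \pmod{q-1}$ and $h_q(b_ib_j^{-\epsilon})\ge g(q)$.
\end{enumerate}
Then, as $q\to\infty$, the points
\[
\Big(P_q(b_1x^{e_1}),\dots,P_q(b_kx^{e_k}),\frac{a_1x^{d_1}}q,\dots,\frac{a_sx^{d_s}}q\Big),\qquad x\in\F_q^\times,
\]
equidistribute in $X^k\times(\R/\Z)^s$.
\end{theorem}

Some restriction like (i) is needed. If $e=(q+1)/2$, then $x^e=x$ for half of all $x$. For almost all primes, we can weaken (i) to the bound that appears in Bourgain's theorem.

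\begin{theorem}\label{almostall}
There is a set $\mathcal P$ of primes of relative density one such that, for $q\in\mathcal P$, Theorem \ref{main} holds with $q^{1-1/A}$ in place of $(\log q)^A$ in {\rm(i)}.
\end{theorem}

We do not know how to prove this for all primes, and our method gives no rate of convergence.

The proofs compare spectral measures for the action of the positive rationals by dilation. For an automorphic form, this measure is an average of squared Euler products on the critical line, and we show that it is singular. The cause is the degeneracy of critical multiplicative chaos, which goes back to J.-P. Kahane \cite{Kah}. A. J. Harper \cite{Ha1,Ha2} used the same phenomenon to obtain better than square-root cancellation in typical character sums. Separating two periods by Euler product weights, in the spirit of M. Radziwi{\l\l} and K. Soundararajan \cite{RS}, is known from other joint equidistribution problems; see \cite{BB} and the account in \cite[\S1.4]{AB}. There the saving comes from two different systems of Hecke eigenvalues, while here it comes from a single form. The passage from two factors to many follows the principle of B. Host \cite{Ho} that singular spectrum turns pairwise independence into independence.

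Our last result is an application to congruences.

\begin{theorem}\label{count}
Fix $A\ge2$ and $T>0$. Let $q$ be a large prime, $b\in\F_q^\times$, and $e$ a positive integer with $(e,q-1)\le A$ and $(e^2-1,q-1)\le(\log q)^A$. The number of integer solutions of
\[
b\,u^ev'\equiv v^eu' \pmod q,\qquad 1\le u,v,u',v'\le T\sqrt q,\qquad (u,v)=(u',v')=1,
\]
is $(36\pi^{-4}T^4+o(1))\,q$, uniformly in $b$ and $e$.
\end{theorem}

\section{Preliminaries}

This section fixes our notation and records the known results that we use.

\subsection{Limits along an ultrafilter}
A bounded sequence converges to $\ell$ if it does so along every non-principal ultrafilter. We therefore fix such an ultrafilter $\omega$ on our set of primes. Let $\F=\prod_q\F_q/\omega$. This is a field containing $\Q$, and $c=(c_q)\in\F^\times$ lies outside $\Q^\times$ if and only if $\lim_\omega h_q(c_q)=\infty$.

For a uniformly bounded family $f=(f_q)$ of functions $f_q:\F_q^\times\to\mathbb C$, we write
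\[
\E f=\lim_\omega\frac1{q-1}\sum_{x\in\F_q^\times}f_q(x).
\]
Let $\mathcal H$ be the Hilbert space obtained from these families and the form $\langle f,f'\rangle=\E f\overline{f'}$, by dividing out null vectors and completing. The group $\F^\times$ acts unitarily on $\mathcal H$ by $(U_tf)(x)=f(tx)$.

An \emph{exponent} is a family $e=(e_q)$ of classes modulo $q-1$ with $(e_q,q-1)\le A$. We identify two exponents that agree on a set in $\omega$. The endomorphism $t\mapsto t^e$ of $\F^\times$ has kernel and cokernel of order at most $A$. A \emph{monomial} is a family of maps $y(x)=bx^e$, with $b\in\F^\times$ and $e$ an exponent.

\subsection{The adelic quotient}
Let $G=\mathrm{PGL}_2$, and let $\bX=G(\Q)\backslash G(\A)$ carry its Haar probability measure. Put $a(r)=\diag(r,1)$ and $M=a(\widehat\Z^\times)$. We denote by $\cC$ the algebra of bounded continuous functions on $\bX$ that are right invariant under some compact open subgroup of $G(\A_f)$ containing $M$, and by $\cC_0$ the subspace of functions of mean zero. As $X=\bX/G(\widehat\Z)$, the algebra $\cC$ contains all bounded continuous functions on $X$.

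For $r\in\Q^\times$, let $T_r$ be right translation by $a(r)\in G(\Q)$. Let $W$ be right translation by $w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\in G(\Q)$. These operators preserve $\cC$ and the integral, since $a(r)$ and $w$ normalize $M$.

Let $z_q(x)\in\bX/G(\Z_q)$ be the class of the adele equal to $\left(\begin{smallmatrix}q&-x\\0&1\end{smallmatrix}\right)$ at $q$ and to the identity elsewhere. Multiplying on the left by the inverse of this rational matrix shows that $z_q(x)$ projects to $P_q(x)$. Conjugating by $a(r)$ and by $w$ shows that
\[
z_q(x)a(r)=z_q(x/r),\qquad z_q(x)w=z_q(1/x)
\]
for $x\in\F_q^\times$, provided that $r$ is a unit at $q$. Each $\varphi\in\cC$ is invariant under $G(\Z_q)$ for large $q$. For a monomial $y$, we may thus define $\varphi[y]\in\mathcal H$ as the family $x\mapsto\varphi(z_q(y(x)))$, and
\begin{equation}\label{equivariance}
\varphi[y/r]=(T_r\varphi)[y],\qquad \varphi[1/y]=(W\varphi)[y].
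\end{equation}

Write $H(r)=|uv|$ if $r=u/v\in\Q^\times$ is in lowest terms, and $H(c)=\infty$ if $c\in\F^\times\setminus\Q^\times$. The series $\sum_{r}H(r)^{-\sigma}$ converges for $\sigma>1$. Its restriction to a finitely generated subgroup of $\Q^\times$ converges for all $\sigma>0$.

\begin{lemma}\label{standard}
We have $\E\varphi[x]=\int\varphi$ for $\varphi\in\cC$. Moreover, for $\varphi,\psi\in\cC_0$ and $r\in\Q^\times$,
\begin{equation}\label{decay}
\langle T_r\varphi,\psi\rangle_{L^2(\bX)}\ll_{\varphi,\psi}H(r)^{-1/3}.
\end{equation}
\end{lemma}

\begin{proof}
The only one-dimensional automorphic representation of $G$ with an $M$-fixed vector is the trivial one. Hence $\cC_0$ is orthogonal to all one-dimensional representations. The first assertion is now the equidistribution of Hecke points \cite{COU}, as the $z_q(x)$ are all but two of the $q+1$ Hecke translates of the identity. The second is the usual bound for matrix coefficients at the finite places \cite[\S9.1]{Ve}. It holds with any exponent below $1/2-7/64$ by the bound of H. Kim and P. Sarnak \cite{KS}.
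\end{proof}

We call a tuple $(y_1,\dots,y_n)$ of monomials \emph{equidistributed} if
\[
\E\prod_{j}\varphi_j[y_j]=\prod_j\int\varphi_j\qquad\text{for all }\varphi_1,\dots,\varphi_n\in\cC .
\]

\begin{lemma}\label{cosets}
Let $c_1,\dots,c_n\in\F^\times$. If $(c_1x,\dots,c_nx)$ is equidistributed, then so is $(c_1y,\dots,c_ny)$ for every monomial $y$. In particular, $\E\varphi[y]=\int\varphi$ for all $\varphi\in\cC$.
\end{lemma}

\begin{proof}
Let $y=bx^e$. We may assume that some $\varphi_j$ has mean zero. The number $r=2^{A!}$ is an $e$-th power in $\F^\times$. By \eqref{equivariance} and a change of variable in $x$, the mean $\E\prod_j\varphi_j[c_jy]$ is therefore unchanged when $\bigotimes_j\varphi_j$ is replaced by
\[
\Phi_N=\frac1N\sum_{m=1}^N\bigotimes_jT_{r^m}\varphi_j .
\]
As $y$ takes each value at most $A$ times, the Cauchy--Schwarz inequality and the hypothesis bound this mean by $A^{1/2}\|\Phi_N\|_{L^2(\bX^n)}$. This is $O(N^{-1/2})$ by \eqref{decay}, and we let $N\to\infty$.
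\end{proof}

\subsection{Linear shifts and exponential sums}
The next two results are the main theorems of \cite{BM} and \cite{Bo}, respectively. The condition in \cite{BM} is that the minimum of the lattice $\{(u,v):u\equiv cv \bmod q\}$ tends to infinity, which is equivalent to ours.

\begin{lemma}[Blomer--Michel]\label{BMlemma}
Let $q$ be prime and $c\in\F_q^\times$. As $h_q(c)\to\infty$, the pairs $((x+i)/q,(cx+i)/q)$, $x\in\F_q$, equidistribute in $(\SL_2(\Z)\backslash\mathbb H)^2$.
\end{lemma}

\begin{lemma}[Bourgain]\label{Bourgain}
Given $s\ge1$ and $\varepsilon>0$, there is $\delta>0$ with the following property. If $c_1,\dots,c_s\in\F_q^\times$, and all of $(d_l,q-1)$ and $(d_l-d_{l'},q-1)$, $l\ne l'$, are less than $q^{1-\varepsilon}$, then
\[
\sum_{x\in\F_q^\times}\exp\Big(\frac{2\pi i}q\sum_{l=1}^sc_lx^{d_l}\Big)\ll_{s,\varepsilon} q^{1-\delta}.
\]
\end{lemma}

\subsection{Joinings}\label{secjoin}
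For a finite set $S$ of primes, let $\Q_S=\R\times\prod_{p\in S}\Q_p$, $\Lambda=\SL_2(\Z[1/S])$ and $X_S=\Lambda\backslash\SL_2(\Q_S)$. For a positive $S$-unit $r$, let $\alpha(r)\in\SL_2(\Q_S)$ have the components $\diag(r,r^{-1})$ at infinity and $\diag(p^{v_p(r)},p^{-v_p(r)})$ at $p\in S$.

\begin{lemma}[Einsiedler--Lindenstrauss]\label{ELlemma}
Let $r_1,r_2$ and $s_1,s_2$ be two pairs of multiplicatively independent positive $S$-units. Let $\nu$ be a probability measure on $X_S^2$ with Haar marginals, invariant and ergodic under the group generated by $(\alpha(r_i),\alpha(s_i))$, $i=1,2$. Then either $\nu$ is the Haar measure, or it is the invariant measure on a closed orbit $\Lambda^2L\cdot(g_1,g_2)$, where $L$ has finite index in
\begin{equation}\label{graph}
\{(h,\epsilon\gamma h\gamma^{-1}):h\in\SL_2(\Q_S),\ \epsilon\text{ central in }\SL_2(\Q_S)\}
\end{equation}
for some $\gamma\in\GL_2(\Q)$.
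\end{lemma}

\begin{proof}
The group $\SL_2(\Q_S)$ is generated by unipotents and has no proper subgroup of finite index. Both homomorphisms $\Z^2\to\SL_2(\Q_S)$ are proper. Their eigenvalues are positive at infinity and powers of $p$ at $p$. By \cite[Theorem 1.4]{EL}, $\nu$ is therefore the invariant measure on an orbit of a finite index subgroup of $\mathbf L(\Q_S)$, where $\mathbf L$ is a $\Q$-subgroup of $\SL_2\times\SL_2$ projecting onto both factors. If $\mathbf L$ is proper, its Lie algebra is the graph of $\mathrm{Ad}(\gamma)$ for some $\gamma\in\GL_2(\Q)$. The normalizer of this graph is \eqref{graph}.
\end{proof}

\section{Proof of Theorem \ref{criterion}}

\subsection{Singularity of the spectrum}
Let $\Gamma=\Q_{>0}$. We identify its dual group with $\Omega=\prod_p\{\xi_p\in\mathbb C:|\xi_p|=1\}$. The spectral measure $\sigma_\varphi$ of $\varphi\in L^2(\bX)$ is the measure on $\Omega$ with $\langle T_r\varphi,\varphi\rangle=\int\xi(r)\,d\sigma_\varphi(\xi)$ for all $r\in\Gamma$.

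\begin{proposition}\label{singular}
For every $\varphi\in\cC_0$, the measure $\sigma_\varphi$ is singular with respect to the Haar measure of $\Omega$.
\end{proposition}

\begin{proof}
For a sequence $c=(c(p))_p$ of complex numbers, we set
\[
Z_N(\xi)=\int_{-\infty}^{\infty}\exp\Big(2\Re\sum_{p\le N}\frac{\overline{c(p)}\,\xi_p}{p^{1/2+iu}}-\sum_{p\le N}\frac{|c(p)|^2}p\Big)\frac{du}{1+u^2}
\]
and $\Omega_c=\{\xi:\sup_NZ_N(\xi)=\infty\}$. The mean of $\exp(2\Re(\beta\xi_p))$ over the unit circle is $\sum_n|\beta|^{2n}/n!^2\le\exp(|\beta|^2)$. So $Z_N$ is a non-negative supermartingale under the Haar measure, and $\Omega_c$ is a null set. Changing finitely many $\xi_p$ changes $Z_N$ by a bounded factor, so $\Omega_c$ is a tail event.

By the spectral decomposition of $L^2(\bX)$, the function $\varphi$ is a sum and integral of $M$-fixed vectors in unitary representations $\pi=\bigotimes_v\pi_v$ of two kinds. In both cases the normalized Hecke eigenvalues $\lambda(p)$ are real and satisfy $|\lambda(p)|\le2p^{7/64}$ by \cite{KS}.
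\begin{enumerate}
\item[(a)] $\pi$ is cuspidal. We put $c(p)=\lambda(p)$ and $t=0$.
\item[(b)] $\pi$ is Eisenstein, with $\lambda(p)=\eta(p)p^{it}+\overline{\eta(p)}p^{-it}$ for a Dirichlet character $\eta$ and a real $t$. We put $c(p)=\eta(p)$. We may assume that $t\ne0$, as a single value of $t$ has measure zero.
\end{enumerate}
At the ramified primes we put $c(p)=0$. Only countably many sequences $c$ occur. It thus suffices to show that the spectral measure of every $M$-fixed vector in $\pi$ is carried by $\Omega_c$. The vectors with this property form a closed subspace, so we need only consider a pure tensor $\bigotimes_vf_v$ of unit vectors, with each $f_p$ fixed by $a(\Z_p^\times)$ and almost all $f_p$ spherical.

The element $a(r)$ acts on $f_p$ as $\pi_p(a(p))^{v_p(r)}$. Let $\nu_p$ be the spectral measure of $f_p$ for the operator $\pi_p(a(p))$, and write $\langle\pi_\infty(a(r))f_\infty,f_\infty\rangle=\int r^{i\tau}d\nu_\infty(\tau)$ for $r>0$. Then the spectral measure of the tensor is the law of
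\[
\xi_p=z_pp^{i\tau},
\]
where $\tau$ and the $z_p$ are independent with laws $\nu_\infty$ and $\nu_p$. For spherical $f_p$, the Hecke relations give
\begin{equation}\label{moments}
\int z\,d\nu_p=\frac{\lambda(p)\sqrt p}{p+1},\qquad \int z^2\,d\nu_p=\frac{p\lambda(p)^2-p-1}{p(p+1)} .
\end{equation}
Both quantities tend to zero as $p\to\infty$.

We fix $\tau$ and show that $\xi\in\Omega_c$ almost surely. The argument is the change of measure familiar from critical branching random walks \cite{Ly}. Implied constants may depend on everything except $N$ and $\xi$. Put $\beta_p=\overline{c(p)}p^{-1/2-it}$. We have
\begin{equation}\label{mertens}
\sum_{p\le N}|\beta_p|^2=\log\log N+O(1),\qquad \Re\sum_{p\le N}\frac{\beta_p\lambda(p)}{\sqrt p}=\log\log N+O(1).
\end{equation}
In case (a), both statements are the Rankin--Selberg estimate for $\sum_{p\le N}\lambda(p)^2/p$ (see \cite{LWY}). In case (b), they follow from Mertens' formula and the bound $\sum_{p\le N}\overline{\eta(p)}^2p^{-1-2it}\ll1$.

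We restrict the integral defining $Z_N$ to $|u-\tau-t|\le1/\log N$. Jensen's inequality and \eqref{mertens} then give
\begin{equation}\label{jensen}
Z_N(\xi)\gg\frac{\exp(Y_N)}{(\log N)^2},
\end{equation}
where
\[
Y_N=2\sum_{p\le N}\kappa_p\Re(\beta_pz_p),\qquad \kappa_p=\frac{\sin(\log p/\log N)}{\log p/\log N}.
\]
For $N^{2^{-j-1}}<p\le N^{2^{-j}}$, we have $\kappa_p=1+O(4^{-j})$, and the sum of $|\beta_p|^2$ over this range is $O(1)$. Also $\beta_p\lambda(p)p^{-1/2}\ll|\beta_p|^2$. It follows from \eqref{moments} and \eqref{mertens} that the mean of $Y_N$ is $2\log\log N+O(1)$. By \eqref{moments}, the variance of $2\Re(\beta_pz_p)$ is $(2+o(1))|\beta_p|^2$. Since $\kappa_p\ge\sin1$, the variance of $Y_N$ tends to infinity.

The summands of $Y_N$ are independent and uniformly bounded. By the central limit theorem, the probability that $Y_N>2\log\log N+B$ tends to $1/2$ for each fixed $B$. In view of \eqref{jensen}, the event $\xi\in\Omega_c$ has probability at least $1/2$. Being a tail event, it has probability one.
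\end{proof}

\subsection{Completion of the proof}
Theorem \ref{criterion} is the case $y=x$ of the following result.

\begin{proposition}\label{orth}
Let $y=bx^e$ be a monomial and $\Delta_e=\{t\in\F^\times:t^e\in\Gamma\}$. Suppose that $K$ is a uniformly bounded family with
\begin{equation}\label{elltwo}
\sum_{t\in\Delta_e}|\langle U_tK,K\rangle|^2<\infty .
\end{equation}
Then $\E(\varphi[y]K)=0$ for all $\varphi\in\cC_0$.
\end{proposition}

\begin{proof}
The group $\Delta_e$ is countable. By \eqref{equivariance} and Lemma \ref{cosets}, for $t\in\Delta_e$,
\[
\langle U_t\varphi[y],\varphi[y]\rangle=\langle T_{t^{-e}}\varphi,\varphi\rangle_{L^2(\bX)} .
\]
The map $t\mapsto t^{-e}$ has finite kernel and sends $\Delta_e$ onto a subgroup $\Gamma'$ of finite index in $\Gamma$. The spectral measure of $\varphi[y]$ for $\Delta_e$ is the image of $\sigma_\varphi$ under the dual maps $\Omega\to\widehat{\Gamma'}\to\widehat{\Delta_e}$. The first is a quotient by a finite group, and the second is the inclusion of an open subgroup. Both carry null sets to null sets. So this spectral measure is singular by Proposition \ref{singular}.

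By \eqref{elltwo}, the spectral measure of $\overline K$ has a density in $L^2(\widehat{\Delta_e})$. Vectors with mutually singular spectral measures are orthogonal, and the assertion follows.
\end{proof}

\section{Proof of Theorem \ref{main}}

We say that two exponents $e,e'$ are \emph{separated} if both of the groups
\begin{equation}\label{Rpm}
R_\pm=\{r\in\Gamma: r^{e\pm e'}=1\text{ in }\F\}
\end{equation}
have finite rank. Condition (i) is used only through the next lemma.

\begin{lemma}\label{sep}
If $(e_q\pm e'_q,q-1)\le(\log q)^A$ for both signs and all $q$ in a set in $\omega$, then $e$ and $e'$ are separated.
\end{lemma}

\begin{proof}
Let $r_1,\dots,r_n\in R_\pm$ be multiplicatively independent. For a small fixed $\delta>0$, the numbers $r_1^{m_1}\cdots r_n^{m_n}$ with $0\le m_i\le\delta\log q$ have numerators and denominators below $\sqrt{q}$. They are therefore distinct modulo $q$. For $q$ in a set in $\omega$, they all lie in a subgroup of $\F_q^\times$ of order $(e_q\pm e_q',q-1)$. Hence $n\le A$.
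\end{proof}

\subsection{Two monomials}
For $z\in X$, let $\hgt(z)$ be the largest imaginary part in the corresponding $\SL_2(\Z)$-orbit in $\mathbb H$. The set $\{\hgt>Y\}$ has measure $3/(\pi Y)$ for $Y\ge1$.

\begin{lemma}\label{rigid}
Let $y=bx^e$ and $y'=b'x^{e'}$ be monomials. Suppose that $t_1,t_2\in\F^\times$ are such that $r_i=t_i^e$ and $s_i=t_i^{e'}$ lie in $\Gamma$, with $r_1,r_2$ multiplicatively independent. If $(y,y')$ is not equidistributed, then the following statements hold.
\begin{enumerate}
\item[(a)] We have $s_1=r_1$ or $s_1=r_1^{-1}$.
\item[(b)] There is $C>0$ such that, for all $Y\ge1$, the limit law of $(P_q(y(x)),P_q(y'(x)))$ gives mass at least $1/(CY)$ to the set $\{\hgt(z)>Y,\ \hgt(z')>Y/C\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $s_1,s_2$ are also multiplicatively independent, since $t\mapsto t^{e'}$ has finite kernel. Choose $\varphi,\psi\in\cC$ with $\E\varphi[y]\psi[y']\ne\int\varphi\int\psi$. Choose $S$ so that the $r_i,s_i$ are $S$-units and $\varphi,\psi$ are functions on
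\[
X_S'=\bX\Big/M\prod_{p\notin S}G(\Z_p).
\]
Strong approximation and the decomposition $\A^\times=\Q^\times\R_{>0}\widehat\Z^\times$ identify $X_S'$ with $X_S/M^1$. Here $M^1$ is the compact group of matrices $\diag(u,u^{-1})$ with $u\in\{\pm1\}\times\prod_{p\in S}\Z_p^\times$. For a positive $S$-unit $r$, the elements $a(r)^2$ and $\alpha(r)$ act in the same way on this space.

Let $\mu$ be the limit along $\omega$ of the laws of $(z_q(y(x)),z_q(y'(x)))$ on $X_S'\times X_S'$. By Lemma \ref{cosets}, it is a probability measure with Haar marginals, and by assumption it is not their product. The substitutions $x\mapsto x/t_i$ show that $\mu$ is invariant under $(a(r_i),a(s_i))$. Its unique $M^1\times M^1$-invariant lift $\tilde\mu$ to $X_S^2$ thus has Haar marginals and is invariant under $(\alpha(r_i),\alpha(s_i))$.

For $r\neq1$, the element $\alpha(r)$ acts ergodically on $X_S$ by Moore's theorem. So almost all ergodic components of $\tilde\mu$ have Haar marginals, and Lemma \ref{ELlemma} applies to them. The components $\nu$ of the second kind in that lemma must have positive total mass.

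Consider such a component. The identity component of its stabilizer is the real group $\{(h,\rho h\rho^{-1}):h\in\SL_2(\R)\}$, where $\rho=g_{2,\infty}^{-1}\gamma g_{1,\infty}$. This group is normalized by $(\alpha(r_1),\alpha(s_1))$, so that $\diag(s_1,s_1^{-1})=\pm\rho\diag(r_1,r_1^{-1})\rho^{-1}$. Comparing eigenvalues gives (a).

For (b), we note that the height of the image in $X$ of $\Lambda g\in X_S$ is
\[
\max_{0\ne \mathbf m\in\Z[1/S]^2}\ \prod_{v\in S\cup\{\infty\}}\|\mathbf mg_v\|_v^{-2}.
\]
This changes by a bounded factor when $g$ is multiplied on the right by a fixed element, or conjugated by a fixed $\gamma\in\GL_2(\Q)$. Hence $\hgt(z')\ge\hgt(z)/C_\nu$ on the support of $\nu$, for some constant $C_\nu$. For large $C$, the components with $C_\nu\le C$ have total mass at least $\pi/(3C)$. Each of them gives mass $3/(\pi Y)$ to the set in (b).
\end{proof}

\begin{proposition}\label{pairs}
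Let $y=bx^e$ and $y'=b'x^{e'}$ be monomials. Then $(y,y')$ is equidistributed if $e=e'$ and $b'/b\notin\Q^\times$, or if $e$ and $e'$ are separated.
\end{proposition}

\begin{proof}
Suppose first that $e=e'$. By Lemma \ref{cosets}, we may take $y=x$ and $y'=cx$ with $c\notin\Q^\times$. We apply Lemma \ref{rigid} with $t_1=2$ and $t_2=3$. By Lemma \ref{BMlemma}, the set in (b) has mass $O(C/Y^2)$ for $Y\ge C$. So (b) fails for large $Y$, and $(y,y')$ is equidistributed.

Now let $e$ and $e'$ be separated, and put
\[
\Delta'=\{t\in\Delta_e:t^{e'}\in\Q^\times\},\qquad R=\{t^e:t\in\Delta'\}\subset\Gamma .
\]

Assume that $R$ has finite rank. As $\Gamma$ is free abelian, $R$ and hence $\Delta'$ are finitely generated. Let $\psi\in\cC_0$ and $K=\psi[y']$. For $t\in\Delta_e$, we have
\[
\langle U_tK,K\rangle=\E\big(\psi[t^{e'}y']\,\overline\psi[y']\big).
\]
This vanishes for $t\notin\Delta'$, by the case already treated. For $t\in\Delta'$, it is $O(H(t^{e'})^{-1/3})$ by \eqref{equivariance}, Lemma \ref{cosets} and \eqref{decay}. Here $t^{e'}$ runs over a finitely generated subgroup of $\Q^\times$, taking each value at most $A$ times. Thus \eqref{elltwo} holds, and Proposition \ref{orth} gives $\E\varphi[y]\psi[y']=0$ for all $\varphi\in\cC_0$. Together with Lemma \ref{cosets}, this shows that $(y,y')$ is equidistributed.

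Assume finally that $R$ has infinite rank. We can then choose $t_1,t_2\in\Delta'$ such that $t_1^e,t_2^e$ are multiplicatively independent and no positive power of $t_1^e$ lies in $R_+R_-$. After squaring $t_1$ and $t_2$, the hypotheses of Lemma \ref{rigid} hold. If $s_1=r_1^{\pm1}$, then $t_1^{e\mp e'}=1$, and so $r_1\in R_\mp$, contrary to our choice. Hence (a) fails, and $(y,y')$ is again equidistributed.
\end{proof}

\subsection{Several monomials}
Let $d_1,\dots,d_s$ be as in Theorem \ref{main}. For $\mathbf c\in\F^s$, let $\theta_{\mathbf c}$ be the family $\exp(2\pi i\sum_lc_lx^{d_l}/q)$. By Lemma \ref{Bourgain},
\begin{equation}\label{theta}
\E\theta_{\mathbf c}=0\qquad(\mathbf c\ne0).
\end{equation}

\begin{proposition}\label{many}
Let $e_1,\dots,e_m$ be pairwise separated exponents. For each $i$, let $B_i\subset\F^\times$ be a finite set whose elements are distinct modulo $\Q^\times$. Then, for all $\mathbf c\in\F^s$ and all $\varphi_{i,b}\in\cC$,
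\begin{equation}\label{factor}
\E\Big(\theta_{\mathbf c}\prod_{i=1}^m\prod_{b\in B_i}\varphi_{i,b}[bx^{e_i}]\Big)=\E\theta_{\mathbf c}\cdot\prod_{i=1}^m\prod_{b\in B_i}\int\varphi_{i,b}.
\end{equation}
\end{proposition}

\begin{proof}
We use an induction of the type introduced by V. Bergelson \cite{Be}. It runs over $m$ and, for fixed $m$, over $n=|B_1|$, the other sets $B_i$ being arbitrary. The case $m=0$ is trivial, and the case $n=0$ is that of $m-1$ exponents.

Let $n\ge1$. We split each $\varphi_{i,b}$ into a constant and a function of mean zero, and discard the constant factors. Terms with fewer than $n$ factors of exponent $e_1$ are covered by the induction hypothesis. It remains to show that the left side of \eqref{factor} vanishes when all $\varphi_{i,b}$ lie in $\cC_0$.

Pick $b_0\in B_1$ and write the product on the left as $\varphi_{1,b_0}[b_0x^{e_1}]\,K$. Put $B_1'=B_1\setminus\{b_0\}$ and $B_i'=B_i$ for $i\ge2$. If $\mathbf c=0$ and $\sum_i|B_i'|\le1$, the assertion follows from Lemma \ref{cosets} or Proposition \ref{pairs}. In the remaining cases we verify \eqref{elltwo} with $e=e_1$, and Proposition \ref{orth} then completes the induction.

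For $t\in\Delta_{e_1}$, we have
\begin{equation}\label{difference}
U_tK\cdot\overline K=\theta_{\mathbf c(t)}\prod_{i=1}^m\prod_{b\in B_i'}\varphi_{i,b}[t^{e_i}bx^{e_i}]\;\overline{\varphi_{i,b}}[bx^{e_i}],
\end{equation}
where $c_l(t)=c_l(t^{d_l}-1)$. Whenever $t^{e_i}b=rb'$ with $b,b'\in B_i'$ and $r\in\Q^\times$, we use \eqref{equivariance} to merge the two corresponding factors into
\[
\big((T_{1/r}\varphi_{i,b})\,\overline{\varphi_{i,b'}}\big)[b'x^{e_i}].
\]
Each factor takes part in at most one such merger. Afterwards, the coefficients belonging to each exponent are distinct modulo $\Q^\times$. As $t^{e_1}$ is rational, exactly $n-1$ factors of exponent $e_1$ remain. The induction hypothesis thus applies to \eqref{difference}, and expresses $\langle U_tK,K\rangle$ as $\E\theta_{\mathbf c(t)}$ times a product of integrals.

If $\mathbf c\ne0$, then $\mathbf c(t)=0$ for at most $A$ values of $t$. So \eqref{elltwo} follows from \eqref{theta}.

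If $\mathbf c=0$, we note that a factor which has not been merged has integral zero, while the integral of a merged factor is bounded by \eqref{decay}. Hence
\[
\langle U_tK,K\rangle\ll\prod_{i=1}^m\prod_{b\in B_i'}u_{i,b}(t),\qquad u_{i,b}(t)=\sum_{b'\in B_i'}H(t^{e_i}b/b')^{-1/3}.
\]
Each map $t\mapsto t^{e_i}b/b'$ is at most $A$-to-one, and $\sum_rH(r)^{-4/3}$ converges. Each $u_{i,b}$ is therefore bounded and lies in $\ell^4(\Delta_{e_1})$. The product has at least two factors, so it lies in $\ell^2(\Delta_{e_1})$ by the Cauchy--Schwarz inequality. This proves \eqref{elltwo}.
\end{proof}

\subsection{Completion of the proof}\label{completion}
By Weyl's criterion, it suffices to show that, for every $\omega$,
\begin{equation}\label{goal}
\E\Big(\theta_{\mathbf c}\prod_{j=1}^k\varphi_j[b_jx^{e_j}]\Big)=\begin{cases}\prod_j\int\varphi_j&\text{if }\mathbf c=0,\\ 0&\text{otherwise,}\end{cases}
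\end{equation}
where $\varphi_j\in C_c(X)$ and $c_l=n_la_l$ with fixed integers $n_l$.

We place $i$ and $j$ in the same class if $e_i=\pm e_j$ as exponents. By \eqref{equivariance}, we may replace the monomial $b_jx^{e_j}$ by its inverse and $\varphi_j$ by $W\varphi_j$. In this way we make the exponents in each class equal. Within a class, condition (i) fails, so (ii) holds on a set in $\omega$. The sign in (ii) is unique for large $q$, as $(e_j,q-1)\le A$. The new coefficients in each class are therefore distinct modulo $\Q^\times$.

For indices in different classes, (i) holds on a set in $\omega$, and the exponents are separated by Lemma \ref{sep}. Now \eqref{goal} follows from Proposition \ref{many} and \eqref{theta}. \qed

\section{Proof of Theorem \ref{almostall}}

We need only a substitute for Lemma \ref{sep}, which comes from the counting argument of C. R. Matthews \cite{Ma}. Let $\mathbf r=(r_1,\dots,r_n)$ be a tuple of multiplicatively independent positive rationals. Let $\mathcal E(\mathbf r)$ be the set of primes $q$ at which the $r_i$ are units and generate a subgroup of $\F_q^\times$ of order at most $q^{1-1/n}$.

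Let $q\in\mathcal E(\mathbf r)$ with $q\le Q$, and put $V=Q^{1-1/n}$. By the pigeonhole principle, $q$ divides the numerator of $r_1^{m_1}\cdots r_n^{m_n}-1$ for some non-zero $\mathbf m\in\Z^n$ with $|m_i|\le V^{1/n}$. There are $O(V)$ such numerators. Each is non-zero and has $O(V^{1/n})$ prime factors. Hence
\[
\#\{q\le Q:q\in\mathcal E(\mathbf r)\}\ll_{\mathbf r} Q^{1-1/n^2},
\]
and $\mathcal E(\mathbf r)$ has relative density zero. There are countably many tuples $\mathbf r$. A diagonal argument thus gives a set $\mathcal P$ of primes, of relative density one, that meets each $\mathcal E(\mathbf r)$ in a finite set.

Now let $\omega$ be a non-principal ultrafilter on a subset of $\mathcal P$, and suppose that $(e_q\pm e_q',q-1)\le q^{1-1/A}$ for both signs on a set in $\omega$. If one of the groups \eqref{Rpm} contained a multiplicatively independent tuple $\mathbf r$ of length $A$, then $\mathcal E(\mathbf r)\cap\mathcal P$ would be infinite. So $e$ and $e'$ are separated, and the argument of Section \ref{completion} applies unchanged. \qed

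\section{Proof of Theorem \ref{count}}

For a lattice $z\in X$, let $f(z)$ be the number of its primitive vectors in $(0,T]^2$. Two distinct such vectors span a parallelogram of area at least one, so the angle between them is at least $1/(2T^2)$. Thus $f$ is bounded. It is continuous almost everywhere, and $\int f=6T^2/\pi^2$ by Siegel's mean value formula.

For $q>T^2$, the value $f(P_q(x))$ is the number of coprime pairs $1\le u,v\le T\sqrt q$ with $u\equiv xv\pmod q$. The number of solutions in Theorem \ref{count} is therefore
\[
\sum_{x\in\F_q^\times}f(P_q(x))f(P_q(bx^e)).
\]
By Theorem \ref{main} with $k=2$ and $s=0$, this is $((6T^2/\pi^2)^2+o(1))q$ along any sequence of admissible triples $(q,b,e)$ with $q\to\infty$. As the sequence is arbitrary, the estimate is uniform. \qed

\end{document}
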